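\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[$L^p$ Spectrum and Growth]{On the $L^p$ spectrum of complete manifolds and discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a converse to Sturm's theorem. A manifold of bounded geometry and dimension at least three has uniformly sub-exponential volume growth if and only if the $L^p$ spectrum of the Laplacian is independent of $p$ for every equivalent metric of bounded geometry. On a normal covering of a closed manifold, the periodic metrics suffice. We also determine all discrete groups for which Wiener's lemma holds, or equivalently whose $\ell^1$ algebra is Hermitian. The finitely generated ones are exactly the virtually nilpotent groups.
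\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected Riemannian manifold, and let $\sigma_p(M,g)$ be the spectrum of $-\Delta$ on $L^p(M)$. For $p\neq2$ this set need not be real. On hyperbolic space, for instance, it is a parabolic region~\cite{DST}. When it does not depend on $p$, one can choose the most convenient exponent to compute it. In this way J-P. Wang~\cite{Wang} showed that the spectrum is $[0,+\infty)$ if the Ricci curvature is non-negative, and Lu and Zhou~\cite{LZ} extended this to Ricci curvature which is non-negative at infinity (see also~\cite{CL}). Both proofs work in $L^1$ and then apply the following result~\cite{Sturm}.

\begin{theorem}[Sturm]\label{sturm}
Suppose that the Ricci curvature of $M$ is bounded below and that the volume grows uniformly sub-exponentially. Then $\sigma_p(M,g)=\sigma_2(M,g)$ for all $p\in[1,\infty]$.
\end{theorem}

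The growth condition means that for each $\eps>0$ the ratio
\[
e^{-\eps r}\,vol(B_x(r))/vol(B_x(1))
\]
is bounded independently of $x$ and $r$. Lu and Zhou conjectured that the hypotheses of Theorem~\ref{sturm} already force the spectrum to be $[0,+\infty)$. This is false, because gaps can occur~\cite{Post,ST}. It leaves the question of what sub-exponential growth does mean for the spectrum. Our first result says that it means exactly the conclusion of Sturm's theorem.

A metric has {\it bounded geometry} if its injectivity radius is positive and its curvature tensor is bounded, together with each covariant derivative. Two metrics are {\it equivalent} if each is bounded by a constant multiple of the other.

\begin{theorem}\label{main}
Let $(M,g)$ be a complete connected manifold of bounded geometry and dimension $n\geq3$. Let $p\in[1,\infty]$, $p\neq2$. Then the following are equivalent, where $g'$ runs over the metrics of bounded geometry equivalent to $g$:
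\begin{enumerate}
\item the volume of $M$ grows uniformly sub-exponentially;
\item $\sigma_p(M,g')=\sigma_2(M,g')$ for every $g'$;
\item $\sigma_p(M,g')\subset\R$ for every $g'$.
\end{enumerate}
If $M$ is a normal Riemannian covering of a closed manifold $M_0$, the same is true when $g'$ runs only over the lifts of smooth metrics on $M_0$.
\end{theorem}

In particular, a closed manifold of dimension at least three has fundamental group of exponential growth if and only if, for some metric on it, the $L^p$ spectrum of the universal covering is not real. This should be compared with the theorem of Brooks~\cite{Brooks} that the bottom of the $L^2$ spectrum detects amenability. The earlier criteria for $p$-dependence known to us use either a positive bottom of the spectrum, as in~\cite{Sturm}, or an explicit description of the geometry, as in~\cite{DST}. Neither is available for a general amenable group of exponential growth.

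\begin{remark}
It is necessary to vary the metric. The three-dimensional Lie group $Sol$ has exponential growth and covers closed manifolds. Its $L^1$ algebra is Hermitian~\cite{LP}, so the $L^p$ spectra of a left-invariant metric are real. Theorem~\ref{main} shows that this fails for other periodic metrics.
\end{remark}

For discrete groups the problem is much older. Let $\ell^1(\Gamma)$ act on $\ell^p(\Gamma)$ by left convolution, and put $f^*(x)=\overline{f(x^{-1})}$. The group $\Gamma$ is {\it Hermitian} (or {\it symmetric}) if every $f=f^*$ has real spectrum in $\ell^1(\Gamma)$. It is {\it quasi-Hermitian} if this holds for finitely supported $f$. For $\Gamma=\Z$ the Hermitian property is equivalent to Wiener's lemma on absolutely convergent Fourier series, and the problem of finding all Hermitian groups goes back to Gelfand and Naimark.

Virtually nilpotent groups are Hermitian~\cite{H70,LP}, and groups of sub-exponential growth are quasi-Hermitian~\cite{H66}. Jenkins~\cite{Jenkins} proved that a group containing a free subsemigroup on two generators is not Hermitian, and there are also locally finite groups which are not~\cite{FRW}. Palma~\cite{Palma} excluded certain groups of large growth rate. Samei and Wiersma~\cite{SW} proved the long-standing conjecture that Hermitian groups, and even quasi-Hermitian groups, are amenable. These results do not decide whether a Hermitian discrete group can have exponential growth, or intermediate growth. The next two theorems characterize both classes.

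\begin{theorem}\label{quasi}
Let $\Gamma$ be a finitely generated group and let $p\in[1,\infty]$, $p\neq 2$. Then the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has sub-exponential growth;
\item every finitely supported $f$ which is invertible on $\ell^2(\Gamma)$ has its inverse in $\ell^1(\Gamma)$;
\item every finitely supported $f=f^*$ has real spectrum on $\ell^p(\Gamma)$.
\end{enumerate}
\end{theorem}

A non-trivial group is called {\it ICC} if all its conjugacy classes other than $\{e\}$ are infinite.

\begin{theorem}\label{herm}
Let $\Gamma$ be any discrete group. Then the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has no ICC quotient;
\item every $f\in\ell^1(\Gamma)$ which is invertible on $\ell^2(\Gamma)$ has its inverse in $\ell^1(\Gamma)$;
\item $\Gamma$ is Hermitian;
\item every symmetric probability measure on $\Gamma$ has real spectrum in $\ell^1(\Gamma)$.
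\end{enumerate}
In particular, a finitely generated group is Hermitian if and only if it is virtually nilpotent.
\end{theorem}

Theorems~\ref{main} and~\ref{quasi} rest on the same observation. If the coefficients of an operator are given random phases, its $\ell^2$ norm drops to roughly the square root of its $\ell^1$ norm. However, the matrix entries of its powers cannot become small on average, since they are integer polynomials in the phases. This use of subharmonicity is in the spirit of Herman~\cite{Herman}.

To pass from graphs to manifolds we use a degeneration of the kind introduced by Colin de Verdi\`ere~\cite{CdV}. The difficulty is that non-real spectrum can disappear under arbitrarily small perturbations, and the integrality is lost as well. Section~\ref{green} gives a version of the estimate which survives perturbation. The proof of Theorem~\ref{herm} is independent of the rest. It uses the switching elements introduced by Frisch, Hartman, Tamuz and Vahidi Ferdowsi~\cite{FHTV} in their work on the Choquet-Deny property.

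\section{Preliminaries.}

For $p<\infty$ the Laplacian on $L^p$ is the generator of the heat semigroup, and for $p=\infty$ it is defined by duality. It is enough to prove Theorems~\ref{main} and~\ref{quasi} for $1\leq p<2$, again by duality. For an operator $T$ we write $\sigma_p(T)$, $r_p(T)$ and $\|T\|_{p\to p}$ for its spectrum, spectral radius and norm on $L^p$.

The first lemma is a form of the interpolation argument in~\cite{SW}.

\begin{lemma}\label{interp}
Let $1\leq p<q<2$. Let $T$ be bounded on $L^p$, and bounded and self-adjoint on $L^2$. If $\sigma_p(T)\subset\R$, then $\sigma_q(T)\subset\sigma_2(T)$, and outside $\sigma_2(T)$ the resolvents on $L^q$ and $L^2$ agree on $L^q\cap L^2$.
\end{lemma}

{\bf Proof.} The resolvents on $L^p$ and $L^2$ agree near infinity, hence on $\C\backslash\R$. By interpolation $\sigma_q(T)\subset\R$. Suppose that $\lambda\in\sigma_q(T)\backslash\sigma_2(T)$. For each $\eps>0$ there is a polynomial $P$ with $P(\lambda)=1$, $|P|\leq2$ on $\sigma_p(T)$, and $|P|\leq\eps$ on $\sigma_2(T)$. The Riesz-Thorin theorem, applied to the powers of $P(T)$, gives
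\[
1\leq r_q(P(T))\leq 2^{1-\theta}\eps^{\theta}
\]
with $\theta=\theta(p,q)>0$. This is false for small $\eps$. The last assertion follows because $\C\backslash\sigma_2(T)$ is connected.

\qed

Throughout the paper, $Z$ is a random $m\times m$ matrix whose entries are independent and uniformly distributed in the annulus $\{1\leq|w|\leq2\}\subset\C$. The norm of a matrix is its operator norm.

\begin{lemma}\label{random}
There is an absolute constant $C_0\geq1$ such that
\begin{enumerate}
\item[(a).] $\E\log\|Z\|\leq\log(C_0\sqrt m)$;
\item[(b).] $\E\log|P(Z)|\geq0$ for every non-zero polynomial $P$ with integer coefficients.
\end{enumerate}
\end{lemma}

{\bf Proof.} Part (a) follows from the standard bound $\E\|Z\|\leq C_0\sqrt m$ for bounded independent entries of mean zero~\cite[Section 4.4]{Ver}. The mean of a plurisubharmonic function over a torus centered at $0$ increases with the radii, so for (b) it suffices to consider the unit torus. Divide $P$ by the largest possible power of the first variable, and then set that variable equal to zero. This does not increase the mean of $\log|P|$. Repeating with the other variables, we end with a non-zero integer.

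\qed

We need a version of (b) for limits of functions of the form $k^{-1}\log|P|$. We use two standard properties of plurisubharmonic (psh) functions~\cite{Hor}.

First, a sequence of psh functions $u_j$ on a domain which is uniformly bounded above, and bounded below at one point, has a subsequence converging in $L^1_{loc}$ to a psh function $u$. Along this subsequence $\varlimsup u_j\leq u$ everywhere.

Second, a function $U(t,z)$ which is psh for $t\neq0$ and locally bounded above near $t=0$ has a unique psh extension across $t=0$. By the maximum principle and upper semi-continuity, the extension satisfies
\begin{equation}\label{slice}
\max_{z\in K}U(0,z)=\lim_{s\to0}\ \max_{|t|=s,\ z\in K}U(t,z)
\end{equation}
for every compact set $K$.

For a psh function $u$ of $d$ variables and $\xi\in\R^d$, let
\[
M_u(\xi)=\max\{u(z):\ |z_i|=e^{-\xi_i},\ 1\leq i\leq d\}.
\]
This is also the maximum over the corresponding closed polydisc.

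\begin{lemma}\label{psh}
Let $\rho$ be psh on $\C^d$. Let $D:\R^d\to\R$ be concave and positively homogeneous of degree one. If $-D\leq M_\rho\leq -D+C$ for some constant $C$, then the mean of $\rho$ over the unit torus is non-negative.
\end{lemma}

{\bf Proof.} We use induction on $d$. For $d=0$ the assertion is $\rho\geq-D(0)=0$. Write $z=(z_1,z')$ and let $\alpha=D(1,0)$. For $T\geq0$ we have $D(T,\xi')\geq\alpha T+D(0,\xi')$. Hence $U=\rho-\alpha\log|z_1|$ is locally bounded above near $z_1=0$, and it extends to a psh function on $\C^d$. Let $\rho'=U(0,\cdot)$, and let
\[
D'(\xi')=\lim_{T\to+\infty}\big(D(T,\xi')-\alpha T\big).
\]
This is a directional derivative of $D$ at $(1,0)$, so it is finite, concave and positively homogeneous. By~\eqref{slice}, $-D'\leq M_{\rho'}\leq-D'+C$. By the sub-mean inequality in $z_1$, the mean of $\rho$ over the unit torus is at least that of $\rho'$, which is non-negative by induction.

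\qed

Note that the conclusion does not involve $C$.

\section{A lower bound for Green's functions}\label{green}

Let $X$ be a countable set. Let $\pi_1={\rm id},\pi_2,\dots,\pi_m$ be permutations of $X$ which generate a transitive group. We form a graph with vertex set
\[
Y=X\times\{1,\dots,m\}\times\Z/3
\]
by joining $(x,s,l)$ to $(\pi_sx,t,l+1)$ for all $x,s,t,l$. This edge is given the {\it label} $(t,s)$. The graph is simple, connected and $2m$-regular. Let $d$ be its distance, let $B(y,k)$ be its closed balls, and let
\[
\omega=\lim_{k\to\infty}\big(\sup_y\#B(y,k)\big)^{1/k}.
\]
By submultiplicativity, the limit exists and equals the infimum over $k$.

For a complex $m\times m$ matrix $z$, let $H_z$ be the symmetric matrix on $Y$ whose entry is $z_{ts}$ on each edge with label $(t,s)$, and zero elsewhere. It has the form $U+U^{t}$, where $U$ is a permutation of $Y$ followed by the action of $z$ on the second coordinate. Thus
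\begin{equation}\label{norm}
\|H_z\|_{2\to2}\leq2\|z\|.
\end{equation}

For a matrix $e$ on $Y$ and $A\geq0$, let $\|e\|_A$ be the supremum of all row sums and column sums of the matrix $\exp(Ad(y,y'))\,|e(y,y')|$. This norm is submultiplicative and dominates $\|e\|_{2\to2}$. Let $\cD=\{z:\|z\|<1/4\}$.

\begin{definition}
Let $0<\eta\leq1/4$. An $(A,\eta)$-perturbation is a family of matrices $e(z)$ on $Y$, $z\in\cD$, such that $\|e(z)\|_A\leq\eta$, and whose entries are holomorphic in $z$ and real for real $z$. Its Green's function is
\[
G_z=(1-H_z-e(z))^{-1}.
\]
\end{definition}

By~\eqref{norm}, $\|G_z\|_{2\to2}\leq4$, and the entries of $G_z$ are holomorphic on $\cD$.

Let $\nu$ be the distribution of $\tau Z/\|Z\|$, where $\tau$ is independent of $Z$ and uniform in $[1/40,1/20]$. This measure has bounded density and compact support in $\cD$, and it is invariant under $z\mapsto e^{i\theta}z$.

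\begin{lemma}\label{mean}
There is an absolute constant $C_1$, and there are $A,\eta,k_0$ depending on $Y$, such that for every $(A,\eta)$-perturbation
\[
\int\log|G_z(y',y)|\,d\nu(z)\geq-k\log(C_1\sqrt m)
\]
whenever $k\geq k_0$ and $d(y,y')\leq k$.
\end{lemma}

{\bf Proof.} Let $C_1=400C_0$, and suppose that the lemma is false. Then there are $(A_j,\eta_j)$-perturbations $e_j$ with $A_j\to\infty$, and points with $d(y_j,y_j')\leq k_j$, where $k_j\to\infty$, such that the psh functions
\[
u_j(z)=k_j^{-1}\log|G_{j,z}(y_j',y_j)|\leq k_j^{-1}\log4
\]
satisfy $\int u_j\,d\nu<-\log(C_1\sqrt m)$.

For $\xi=(\xi_{ts})$ with positive entries, let $d_\xi$ be the distance on $Y$ in which the edges with label $(t,s)$ have length $\xi_{ts}$. The functions $\xi\mapsto d_\xi(y_j,y_j')/k_j$ are concave and homogeneous, and lie between $0$ and $\max\xi_{ts}$. Passing to a subsequence, we assume that they converge to a function $D(\xi)$. Let $\one$ be the matrix with all entries $1$, write $\xi+c$ for $\xi+c\one$, and put
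\[
\kappa=D(\one)\in[0,1],\qquad c_1=\log8,\qquad c_2=\log(8m).
\]

We first estimate $u_j$ near the origin. Inequalities between matrices, and absolute values of matrices, are understood entry by entry. Fix $\xi$ with all entries larger than $c_2$. Let $r_{ts}=e^{-\xi_{ts}}$ and $H=H_r$, so that $H\geq0$ and $\|H\|_{2\to2}\leq1/4$. Let
\[
Q=(1-H/2)^{-1},\qquad Q'=(1-2H)^{-1}.
\]
Since $Q\geq(H/2)^iQ$ for every $i$, we have the Harnack inequality
\[
Q(y'',y)\leq(2/\min r_{ts})^{d(y',y'')}\,Q(y',y),
\]
and the same holds for $Q'$. Therefore, once $\exp(A_j)\geq2/\min r_{ts}$,
\begin{equation}\label{dom}
|e_j(z)|\,Q\leq Q/4,\qquad |e_j(z)|\,Q'\leq Q'/4.
\end{equation}

At the real point $z=r$ we have
\[
(1-H-e_j)Q=2(1-P),\qquad\text{where }P=\tfrac12(1+e_j)Q.
\]
Here $\|P\|_{2\to2}\leq5/7$. Since $e_j(r)$ is real, \eqref{dom} gives $P\geq\frac38Q\geq H/8$. Hence
\begin{equation}\label{low}
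G_{j,r}=\frac12\,Q\sum_{i\geq0}P^i\geq\frac12\sum_{i\geq0}(H/8)^i\geq\frac12\exp(-d_{\xi+c_1}).
\end{equation}

If $|z_{ts}|\leq r_{ts}$ for all $t,s$, then $(H+|e_j(z)|)Q'\leq\frac34Q'$, so $|G_{j,z}|\leq4Q'$. There are $(2m)^i$ paths with $i$ steps from a given vertex, and each contributes at most $(4m)^{-i}\exp(-d_{\xi-c_2})$ to the corresponding entry of $Q'$. Hence
\begin{equation}\label{up}
|G_{j,z}|\leq8\exp(-d_{\xi-c_2}).
\end{equation}

By~\eqref{low}, a subsequence of $u_j$ converges in $L^1_{loc}(\cD)$ to a psh function $u$. It satisfies
\begin{equation}\label{bad}
\int u\,d\nu\leq-\log(C_1\sqrt m).
\end{equation}
By~\eqref{low} and~\eqref{up}, whenever all entries of $\xi$ exceed $c_2$,
\begin{equation}\label{sandwich}
-D(\xi+c_1)\leq M_u(\xi)\leq-D(\xi-c_2).
\end{equation}

In particular $u(z)\leq\kappa(\log\max|z_{ts}|+c_2)$ near $0$. So the function $u(wz)-\kappa\log|w|$ has a psh extension across $w=0$. Let $\rho(z)$ be its restriction to $w=0$. It is defined on all of $\C^{m^2}$, and $\rho(wz)=\rho(z)+\kappa\log|w|$ for $w\neq0$. Let
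\[
D_1(\xi)=\lim_{T\to+\infty}\big(D(\xi+T)-\kappa T\big)
\]
be the directional derivative of $D$ at $\one$. It is concave and positively homogeneous on $\R^{m^2}$, and $D_1(\xi+c)=D_1(\xi)+\kappa c$. By~\eqref{slice} and~\eqref{sandwich},
\[
-D_1-\kappa c_1\leq M_\rho\leq-D_1+\kappa c_2.
\]
Lemma~\ref{psh}, applied to $\rho+\kappa c_1$, shows that the mean of $\rho$ over the unit torus is at least $-\kappa c_1$. Hence $\E\rho(Z)\geq-\kappa c_1$. Using the sub-mean inequality in $w$ and Lemma~\ref{random}, we get
\[
\int u\,d\nu\geq\int\rho\,d\nu=\E\rho(Z)-\kappa\,\E\log\frac{\|Z\|}{\tau}\geq-\log(320C_0\sqrt m).
\]
This contradicts~\eqref{bad}.

\qed

The main result of this section is the following.

\begin{prop}\label{growth}
Let $A,\eta$ be as in Lemma~\ref{mean}. Let $1<q<2$ and $\gamma=\frac1q-\frac12$. Suppose that some $(A,\eta)$-perturbation satisfies
\[
\sup_y\|G_z(\cdot,y)\|_{\ell^q}<\infty\qquad\text{for every real }z\in\cD.
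\]
Then
\begin{equation}\label{key}
\omega^{1/q}\leq C_1\sqrt m\,(2m+1)^{\gamma/2}.
\end{equation}
\end{prop}

{\bf Proof.} Choose $y_k$ with $\#B(y_k,k)\geq\omega^k$, and consider the psh functions
\[
v_k(z)=\frac1k\log\|G_z(\cdot,y_k)\|_{\ell^q(B(y_k,k))}.
\]
By the inequality of arithmetic and geometric means and Lemma~\ref{mean},
\begin{equation}\label{vlow}
\int v_k\,d\nu\geq\frac1q\log\omega-\log(C_1\sqrt m)
\end{equation}
for $k\geq k_0$. By H\"older's inequality, $v_k\leq\gamma\log(2m+1)+k^{-1}\log4$ on $\cD$. By assumption, $\varlimsup v_k\leq0$ at real points.

Let $\|z\|\leq1/20$. Then ${\rm Re}\,z+w\,{\rm Im}\,z\in\cD$ for $|w|\leq3$, and this matrix is real when $w$ is real. In the upper half of the disc $|w|<3$, the semicircle has harmonic measure $\frac4\pi\arctan\frac13<\frac12$ at $w=i$. Fatou's lemma therefore gives
\[
\varlimsup_{k\to\infty}v_k(z)\leq\frac\gamma2\log(2m+1).
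\]
A second application of Fatou's lemma, together with~\eqref{vlow}, proves~\eqref{key}.

\qed

\section{Proof of Theorem~\ref{main}}

For metrics of bounded geometry, the volumes of unit balls are bounded above and below, so (1) is unchanged on passing to an equivalent metric. Thus (1) implies (2) by Theorem~\ref{sturm}, and clearly (2) implies (3). We assume that (3) holds and (1) fails, and derive a contradiction. Fix $q\in(p,2)$. In the covering case, $\Gamma$ denotes the deck group, and the metrics constructed below are $\Gamma$-invariant.

\smallskip

{\bf The graph.} Let $X\subset M$ be a maximal $1$-separated set or, in the covering case, an orbit $\Gamma o$. Every point of $M$ is within a fixed distance $r_0$ of $X$. Let $N(R)$ be the largest number of points of $X$ in a closed ball of radius $R$ centered on $X$. The function $N(R+2r_0)$ is submultiplicative, so
\[
h=\lim_{R\to\infty}R^{-1}\log N(R)
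\]
exists. Since (1) fails, $h>0$.

For large $R$ there are $m\leq2N(R)$ permutations $\pi_s$ of $X$, including the identity, such that $\{\pi_sx\}_s$ is exactly the set of points of $X$ within distance $R$ of $x$. In the covering case, use right multiplication by the elements $s\in\Gamma$ with $dist(o,so)\leq R$. In the general case, color the pairs of distinct points at distance at most $R$ with fewer than $2N(R)$ colors, so that pairs of the same color are disjoint. Each color then defines an involution.

Let $Y$ be the associated graph. Two points of $X$ at distance at most $k(R-2r_0)$ are related by a product of $k$ of the permutations. Thus
\[
\log\omega\geq h(R-2r_0),\qquad \log m\leq hR+o(R).
\]
Since $\frac1q>\frac12+\frac\gamma2$, we can fix $R$ so that \eqref{key} is false. Fix $A,\eta$ as in Lemma~\ref{mean}.

The entries of $H_z$ have both signs for real $z$, whereas conductances are positive. We therefore double the graph. Let $\cG$ have vertex set $V=Y\times\{\pm1\}$ and the following edges $\mathsf e$, with conductances $c_{\mathsf e}(z)$:
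\begin{enumerate}
\item[(i)] if $yy'$ is an edge of $Y$ with label $(t,s)$, then $(y,\iota)$ is joined to $(y',\iota')$ with conductance $1+\iota\iota'z_{ts}/2$;
\item[(ii)] $(y,1)$ is joined to $(y,-1)$ with conductance $E=2me^A+1$.
\end{enumerate}
The graph $\cG$ is simple and $(4m+1)$-regular, and it is quasi-isometric to $M$. Let
\[
L_zu(v)=\sum_{v'\sim v}c_{vv'}(z)(u(v)-u(v')),\qquad \lambda=4m+2E-1.
\]
Splitting functions into their even and odd parts in $\iota$, we have
\begin{equation}\label{split}
L_z-\lambda=(1-2E-2H_{\one})\oplus(1-H_z).
\end{equation}
By the choice of $E$, the inverse of the first summand has $\|\cdot\|_A$-norm at most $1$.

\smallskip

{\bf The metrics.} The next lemma is where $\cG$ is placed inside $M$.

\begin{lemma}\label{model}
There are $\eps\in(0,1/10)$, a metric $g_0$ of bounded geometry equivalent to $g$, and an inclusion $V\subset M$ which puts the vertices over $x\in X$ at bounded distance from $x$, such that for the metric $g_0$
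\begin{enumerate}
\item[(a).] each ball $B_v(1+3\eps)$, $v\in V$, is Euclidean, and no three of these balls meet;
\item[(b).] two of them meet exactly when their centers are adjacent in $\cG$, and their union is then isometric to the union of two Euclidean balls with centers at distance $2$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Fix $4m+1$ distinct unit vectors in $\R^n$. Put the vertices over $x$ at uniformly separated points near $x$. In a small normal coordinate ball around each vertex, let the edges start in these directions. Complete each edge by a smooth arc of bounded length avoiding the small balls. Since $n\geq3$, general position makes the arcs embedded and disjoint. Choose a normal framing along each arc.

In the covering case this is done for the finite graph $\cG/\Gamma$ in $M_0$, with the arcs in the prescribed homotopy classes. In the general case, divide the edges into finitely many classes so that edges in one class are far apart, and treat one class at a time. Each new arc has to avoid a bounded number of balls and earlier arcs. By bounded geometry these local configurations form a precompact family in the $C^\infty$ topology, and a choice which works for one configuration works for all nearby ones. So the arcs, their framings and their tubular neighborhoods can be chosen with uniform bounds.

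Now take a Euclidean ball of radius $1+4\eps$ for each vertex. For each of the chosen directions, consider the lens in which this ball meets its translate by distance $2$ in that direction. For small $\eps$ these lenses are disjoint. Glue the balls isometrically along the lenses according to the edges of $\cG$, matching the framings. We obtain a flat manifold which is a regular neighborhood of $\cG$. It can be shrunk into an arbitrarily thin neighborhood of $\cG$, using the same model at every vertex. Hence it embeds in $M$ with uniform bounds. We take $g_0$ to be the flat metric on the balls of radius $1+3\eps$, and join it to $g$ by a cut-off function.

\qed

From now on, distances, gradients and integrals refer to $g_0$. Let $T$ be a large parameter. Constants $C$ and terms $o(1)$, as $T\to\infty$, are uniform in $v\in V$ and $z\in\cD$. Let
\[
\phi=dist(\cdot,V),\qquad a=e^{-T\phi^2}.
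\]
The function $\phi$ is bounded and Lipschitz. By mollification we obtain a smooth function $\tilde a$, with all derivatives bounded, such that $|\tilde a/a-1|\leq1/T$.

For each edge $\mathsf e=vv'$, take a cut-off function $\vartheta_{\mathsf e}$ which equals $1$ on $B_v(1+2\eps)\cap B_{v'}(1+2\eps)$ and is supported in $B_v(1+3\eps)\cap B_{v'}(1+3\eps)$, using one model for all edges. Let
\[
b_z=1+\sum_{\mathsf e}(c_{\mathsf e}(z)-1)\vartheta_{\mathsf e}.
\]
Then ${\rm Re}\,b_z\geq1/2$ and $|b_z|\leq E$. For real $z\in\cD$, define
\[
g_z=(b_z\tilde a)^{\frac2{n-2}}g_0.
\]
For fixed $T$, this metric has bounded geometry and is equivalent to $g$.

\smallskip

{\bf Reduction to the graph.} For $u\in H^1(M)$, let $I_v(u)$ be the mean of $u$ over $B_v(1/2)$ with respect to the weight $a$. Let $W$ be the space of those $u$ for which all these means vanish.

\begin{lemma}\label{hardy}
For $w\in W$ and large $T$, we have
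\[
\int_Ma|w|^2\leq\frac CT\int_Ma|\nabla w|^2.
\]
\end{lemma}

{\bf Proof.} On each ball $B_v(1/2)$ this is the Poincar\'e inequality for a Gaussian measure on a convex set. By the Laplacian comparison theorem, $\Delta\phi^2\leq C$ in the sense of distributions. So ${\rm div}(a\nabla\phi^2)\leq a(C-4T\phi^2)$, and
\[
\int(4T\phi^2-C)a|w|^2\leq4\int a\phi|w||\nabla w|\leq2T\int a\phi^2|w|^2+\frac2T\int a|\nabla w|^2.
\]
It follows that
\[
\Big(\frac T2-C\Big)\int_{\phi\geq1/2}a|w|^2\leq C\int_{\phi<1/2}a|w|^2+\frac2T\int a|\nabla w|^2,
\]
which proves the lemma.

\qed

For an edge $\mathsf e=vv'$, use Euclidean coordinates $(s,\mathbf y)\in\R\times\R^{n-1}$ with $v=(-1,0)$ and $v'=(1,0)$. Let $\delta=\eps/8$. The cap $B_v(1+\eps)\cap\{s\geq-\delta\}$ lies in the set where $\vartheta_{\mathsf e}=1$. Hence the caps of different edges are disjoint, and on each of them
\[
b_z=c_{\mathsf e}(z),\qquad \phi^2=(1-|s|)^2+|\mathbf y|^2.
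\]
Let $\beta$ be an even cut-off function supported in $(-\delta,\delta)$ and equal to $1$ on $[-\delta/2,\delta/2]$. Define $\theta(s)$ by
\[
\theta'(s)=-k_T\,\beta(s)e^{T(1-|s|)^2},\qquad\theta(-\delta)=1,\quad\theta(\delta)=0.
\]
The constant $k_T$ is comparable to $Te^{-T}$. We have $\theta(s)+\theta(-s)=1$ and $|\theta'|\leq CT$. Let $\zeta_v$ be a radial cut-off function supported in $B_v(1+\eps)$ and equal to $1$ on $B_v(1+\eps/2)$. Put
\[
\chi_v=\zeta_v\prod_{\mathsf e\ni v}\theta(s_{\mathsf e}),
\]
where $s_{\mathsf e}$ is the coordinate $s$ of the edge $\mathsf e$. Then $I_{v'}(\chi_v)=\delta_{vv'}$.

We normalize by the constants
\[
\alpha_T=k_T(\pi/T)^{\frac{n-1}2},\qquad\mu_T=\int_{B_v(1/2)}a^{\frac n{n-2}}.
\]
The second is comparable to $T^{-n/2}$, so $\alpha_T/\mu_T\to0$. For $z\in\cD$, consider the bilinear form
\[
\mathcal B_z(u,u')=\frac1{\alpha_T}\int b_z\tilde a\,\nabla u\cdot\nabla u'-\frac\lambda{\mu_T}\int(b_z\tilde a)^{\frac n{n-2}}uu'.
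\]
It is holomorphic in $z$. For real $z$, $\alpha_T\mathcal B_z$ is the form of the operator
\[
-\Delta_{g_z}-\lambda_T,\qquad\lambda_T=\lambda\alpha_T/\mu_T.
\]

\begin{lemma}\label{modes}
As $T\to\infty$, we have
\begin{enumerate}
\item[(a).] $\mathcal B_z(\chi_v,\chi_{v'})=(L_z-\lambda)(v,v')+o(1)$, and the left side vanishes unless $v,v'$ are equal or adjacent;
\item[(b).] for all $w\in H^1(M)$,
\[
|\mathcal B_z(\chi_v,w)|^2\leq\frac{o(1)}{\alpha_T}\int_{B_v(1+\eps)}a\,(|w|^2+|\nabla w|^2).
\]
\end{enumerate}
\end{lemma}

{\bf Proof.} The measure $\mu_T^{-1}a^{n/(n-2)}dV$ concentrates to a unit mass at each vertex. So the second term of $\mathcal B_z$ contributes $-\lambda\delta_{vv'}+o(1)$ to (a). It satisfies (b) by the Cauchy inequality, since $a^{n/(n-2)}\leq a$ and $\alpha_T/\mu_T\to0$.

For the first term we begin with $a$ in place of $\tilde a$. Let $\Sigma=\{\phi^2\geq1+\eps/2\}$. On the support of $\chi_v$ all $s_{\mathsf e}\leq\delta$, so $\phi^2\geq dist(\cdot,v)^2-4\delta$ there. Thus the part of this support outside $B_v(1+\eps/2)$ lies in $\Sigma$. Also
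\begin{equation}\label{sigma}
T^2\int_{\Sigma\cap B_v(1+\eps)}a=o(\alpha_T).
\end{equation}

Outside $\Sigma$, the gradient of $\chi_v$ is supported in the slabs $\{|s_{\mathsf e}|<\delta\}$. In the slab of $vv'$ we have, outside $\Sigma$, $\chi_v=\theta$ and $\chi_{v'}=1-\theta$. In the whole slab,
\begin{equation}\label{flux}
a\nabla\theta=-k_T\,\beta(s)e^{-T|\mathbf y|^2}\pa_s.
\end{equation}
The probability measure $|\theta'|ds$ concentrates at $s=0$, so the integral of $a|\nabla\theta|^2$ over the slab is $(1+o(1))\alpha_T$. This gives (a).

For (b), write $\nabla\chi_v=\zeta_v\sum_{\mathsf e}\nabla\theta(s_{\mathsf e})+\big(\prod_{\mathsf e}\theta(s_{\mathsf e})\big)\nabla\zeta_v$. Integrate by parts in the terms of the first sum, where $b_z$ is constant. All the terms containing $\nabla\zeta_v$ are supported in $\Sigma$, and they satisfy (b) by~\eqref{sigma}. The remaining terms are $-\alpha_T^{-1}c_{\mathsf e}\int\zeta_v\,{\rm div}(a\nabla\theta)\,w$. Since $\beta'=0$ for $|s|\leq\delta/2$, \eqref{flux} gives
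\[
\int\zeta_v^2\,a^{-1}|{\rm div}(a\nabla\theta)|^2\leq Ck_T^2e^{T(1-\delta/2)^2}=o(\alpha_T),
\]
and (b) follows from the Cauchy inequality.

Finally, $\int a|\nabla\chi_v|^2\leq C\alpha_T$ and $|\tilde a/a-1|\leq1/T$. So both estimates remain true with $\tilde a$.

\qed

By Lemma~\ref{hardy}, $\mathcal B_z$ is coercive on $W$ for large $T$. Let $w_v\in W$ be the solution of
\[
\mathcal B_z(w_v,w)=\mathcal B_z(\chi_v,w)\qquad\text{for all }w\in W,
\]
and define a matrix on $V$ by
\[
F_z(v',v)=\mathcal B_z(\chi_v-w_v,\chi_{v'}).
\]
Its entries are holomorphic in $z$ and real for real $z$.

\begin{lemma}\label{reduce}
For every fixed $A'>0$,
\[
|F_z(v',v)-(L_z-\lambda)(v',v)|\leq o(1)\exp(-A'd_{\cG}(v,v')).
\]
\end{lemma}

{\bf Proof.} By Lemma~\ref{modes}(a), we only need to estimate $\mathcal B_z(w_v,\chi_{v'})$. Since $\cG$ is quasi-isometric to $M$, there is a bounded function $\psi$, with Lipschitz constant at most $CA'$, which for each $v''\in V$ equals
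\[
A'\min\big(d_\cG(v,v''),d_\cG(v,v')\big)
\]
on $B_{v''}(1/2)$. Multiplication by $e^\psi$ preserves $W$. Let $f=e^\psi w_v$ and $J^2=\alpha_T^{-1}\int a|\nabla f|^2$. We have
\[
\nabla w_v\cdot\nabla(e^\psi\bar f)=(\nabla f-f\nabla\psi)\cdot(\nabla\bar f+\bar f\nabla\psi).
\]
By Lemma~\ref{hardy} and Lemma~\ref{modes}(b),
\[
\Big(\frac12-o(1)\Big)J^2\leq{\rm Re}\,\mathcal B_z(w_v,e^\psi\bar f)={\rm Re}\,\mathcal B_z(\chi_v,e^\psi\bar f)\leq o(1)J.
\]
Thus $J=o(1)$. The same two lemmas give $|\mathcal B_z(e^{-\psi}f,\chi_{v'})|\leq o(1)e^{-\psi(v')}J$.

\qed

{\bf End of the proof.} Take $A'>A+\log(4m+1)$. By Lemma~\ref{reduce} we can fix $T$ so that, in the splitting~\eqref{split}, each of the four blocks of $F_z-(L_z-\lambda)$ has $\|\cdot\|_A$-norm at most $\eta/2$. Then the even block of $F_z$ has an inverse of norm at most $2$. Its Schur complement has the form
\[
1-H_z-e(z),\qquad\|e(z)\|_A\leq\frac\eta2+\frac{\eta^2}2\leq\eta.
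\]
So $e(z)$ is an $(A,\eta)$-perturbation, $F_z$ is invertible on $\ell^2(V)$, and the odd block of $F_z^{-1}$ is the Green's function $G_z$.

Let $z\in\cD$ be real. The space $H^1(M)$ is the direct sum of $W$ and the closed span of the $\chi_v$, which is isomorphic to $\ell^2(V)$. The matrix $F_z$ is the Schur complement of $\mathcal B_z|_W$ in this decomposition. Hence $\mathcal B_z$ defines an isomorphism from $H^1(M)$ to its dual, and
\[
\lambda_T\notin\sigma_2(M,g_z).
\]
Moreover $F_z^{-1}(v',v)=I_{v'}(u_v)$, where $u_v$ is the solution of $\mathcal B_z(u_v,\cdot)=I_v$. This equation says that
\[
(-\Delta_{g_z}-\lambda_T)u_v=f_v,
\]
where $f_v$ is supported in $B_v(1/2)$ and bounded independently of $v$.

By (3), $\sigma_p(M,g_z)$ is real. Lemma~\ref{interp}, applied to $(1-\Delta_{g_z})^{-1}$, shows that the $L^2$ resolvent at $\lambda_T$ is bounded on $L^q$. So the functions $u_v$ are bounded in $L^q(M)$, and the columns of $F_z^{-1}$ and of $G_z$ are bounded in $\ell^q$. This holds for every real $z\in\cD$. Proposition~\ref{growth} now gives~\eqref{key}, contrary to the choice of $R$. The theorem is proved.

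\qed

\section{Discrete groups}

We identify $f\in\ell^1(\Gamma)$ with the operator of left convolution by $f$, and write $\|f\|_1$ for its $\ell^1$ norm. We shall use the following observation of Hulanicki twice. If $f$ is invertible on $\ell^2$, then for small $c>0$ the elements $1-cf^*f$ and $1-cff^*$ have $r_2<1$. If $r_1=r_2$ for these two elements, then $f^*f$ and $ff^*$, and hence $f$, are invertible in $\ell^1(\Gamma)$.

\smallskip

{\bf Proof of Theorem~\ref{quasi}.} If $f$ has finite support $S$, then
\[
\|f^k\|_1\leq(\#S^k)^{1/2}\|f^k\|_{2\to2}.
\]
So (1) implies $r_1(f)=r_2(f)$, and (2) follows. Clearly (2) implies (3).

Assume (3), and fix $q\in(p,2)$. Let $f$ be finitely supported. For $|w|=1$, the element $f+w^2f^*$ is $w$ times a self-adjoint element. By Lemma~\ref{interp}, $r_q(f+w^2f^*)\leq2\|f\|_{2\to2}$. The spectral radius of a holomorphic family is subharmonic~\cite{Ves}, so at $w=0$ we get
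\begin{equation}\label{radius}
r_q(f)\leq2\|f\|_{2\to2}.
\end{equation}

Let $S$ be the ball of radius $R$ in a word metric, let $m=\#S$, and let $h$ be the exponential growth rate, so that $\#S^k\geq e^{hRk}$. Index the entries of $Z$ by $S\times S$. For $l\geq2$, put
\[
f_Z=\sum_{s_1,\dots,s_l\in S}Z_{s_1s_2}Z_{s_2s_3}\cdots Z_{s_{l-1}s_l}\,\delta_{s_1s_2\cdots s_l}.
\]
This is the sum of all entries of the operator matrix $U(ZU)^{l-1}$, where $U={\rm diag}(\delta_s)_{s\in S}$ is unitary. Hence
\begin{equation}\label{fz}
\|f_Z\|_{2\to2}\leq m\|Z\|^{l-1}.
\end{equation}

For each $x\in S^{lk}$, the coefficient $f_Z^k(x)$ is a non-zero integer polynomial in $Z$. By Lemma~\ref{random}(b) and the inequality of arithmetic and geometric means,
\[
\frac1k\,\E\log\|f_Z^k\|_{q\to q}\geq\frac1{qk}\log\#S^{lk}\geq\frac{hRl}q.
\]
Along $k=2^j$, the functions $k^{-1}\log\|f_Z^k\|_{q\to q}$ are bounded above and decrease to $\log r_q(f_Z)$. By monotone convergence, \eqref{radius}, \eqref{fz} and Lemma~\ref{random}(a),
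\[
\frac{hRl}q\leq\log(2m)+(l-1)\log(C_0\sqrt m).
\]
Divide by $Rl$, let $l\to\infty$, and then let $R\to\infty$. We obtain $h/q\leq h/2$. Since $q<2$, this forces $h=0$.

\qed

For Theorem~\ref{herm} we need the following variant of the super-switching lemma of~\cite{FHTV} (see also~\cite{EK}).

\begin{lemma}\label{switch}
Let $\Gamma$ be ICC, and let $F=F^{-1}$ be a finite subset containing $e$. Then there is $g\notin F^3$ such that
\begin{enumerate}
\item[(a).] the map $(x,y)\mapsto xgy$ is injective on $F\times F$;
\item[(b).] either $g^2=e$, or $FgF\cap Fg^{-1}F=\emptyset$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Consider the points of $F^5$ and the sets
\[
\{g:g^{-1}xg=y\}\quad(x,y\in F^6\backslash\{e\}),\qquad\{g:(gx)^2=c\}\quad(x\in F^2,\ c\in F^4\backslash\{e\}).
\]
Each of them lies in a coset of a subgroup of infinite index, namely the trivial group, the centralizer of $x$, or the centralizer of $c$. By B.~H.~Neumann's lemma~\cite{Neu}, finitely many such cosets do not cover $\Gamma$. Take $g$ outside all of them. Then (a) holds for $g$, and also for $gx$ for any $x\in F^2$.

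If $FgF$ and $Fg^{-1}F$ are disjoint, we are done. Otherwise $gxg=y$ for some $x,y\in F^2$. Then $(gx)^2=yx\in F^4$, so $(gx)^2=e$, and $gx$ has the required properties.

\qed

\begin{prop}\label{icc}
Every ICC group carries a symmetric probability measure whose spectrum in $\ell^1$ is not real.
\end{prop}

{\bf Proof.} We construct non-negative symmetric functions $a_j$ such that $R_j=(i-a_j)^{-1}$ exists in $\ell^1(\Gamma)$. We start with $a_0=0$. Given $a_j$, put $M_j=\|R_j\|_1$ and $t_j=1/(4M_j)$.

Let $F$ be a large finite symmetric set containing $e$, let $g$ be given by Lemma~\ref{switch}, and let $\mu_j=\frac12(\delta_g+\delta_{g^{-1}})$. If $R$ is supported in $F$, there is no cancellation in $R+t_jR\mu_jR$, so
\[
\|R+t_jR\mu_jR\|_1=\|R\|_1+t_j\|R\|_1^2.
\]
We apply this to the restriction of $R_j$ to $F$. The error made by restricting tends to zero as $F$ grows, uniformly in $g$. Thus for $F$ large enough
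\[
\|R_j+t_jR_j\mu_jR_j\|_1\geq\Big(\frac54-\frac1{24}\Big)M_j.
\]
Let $a_{j+1}=a_j+t_j\mu_j$. Then
\[
R_{j+1}=\sum_{k\geq0}(t_jR_j\mu_j)^kR_j,
\]
and the terms with $k\geq2$ have total norm at most $M_j/12$. Hence $M_{j+1}\geq\frac98M_j$.

It follows that $\sum t_j<\infty$, so $a_j$ converges in $\ell^1(\Gamma)$ to a non-zero, non-negative symmetric function $a$. If $i-a$ were invertible, the $M_j$ would be bounded. Therefore $i/\|a\|_1$ belongs to the spectrum of $a/\|a\|_1$.

\qed

\begin{prop}\label{fc}
If $\Gamma$ has no ICC quotient, then $r_1(f)=r_2(f)$ for all $f\in\ell^1(\Gamma)$.
\end{prop}

{\bf Proof.} For a normal subgroup $N$, define
\[
\|f\|_N=\sum_{C\in\Gamma/N}\|f|_C\|_{2\to2},\qquad r_N(f)=\inf_k\|f^k\|_N^{1/k},
\]
where $f|_C$ is extended by zero. These norms are submultiplicative, and they decrease as $N$ increases. They give the $\ell^1$ norm for $N=\{e\}$ and the operator norm for $N=\Gamma$. Note that $\|f|_{xN}\|_{2\to2}\leq\|f\|_{2\to2}$. Indeed, $f|_{xN}=\sum_CP_{xC}fP_C$, where $P_C$ is the orthogonal projection onto $\ell^2(C)$.

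Call $N$ {\it good} if $r_N=r_1$ on $\ell^1(\Gamma)$. The trivial subgroup is good. If $N$ is the union of a chain of good subgroups $N_\alpha$, then $\|f\|_N=\inf_\alpha\|f\|_{N_\alpha}$. This is clear for finitely supported $f$, and follows in general by approximation. Exchanging two infima, we get $r_N=\inf_\alpha r_{N_\alpha}=r_1$. By Zorn's lemma there is a maximal good subgroup $N$. We must show that $N=\Gamma$.

Suppose not. Let $K/N$ be the set of elements of $\Gamma/N$ with finite conjugacy class. This is a normal subgroup, and it is non-trivial because $\Gamma/N$ is not ICC. We claim that $K$ is good.

Write $f=f_0+f_1$ with $f_0$ finitely supported. There is a finite set $\Phi\subset K/N$, containing the identity and invariant under conjugation by $\Gamma/N$, such that for each $C\in\Gamma/K$ the image of the support of $f_0|_C$ in $\Gamma/N$ lies in a translate of $\Phi$. The group generated by $\Phi$ has center of finite index. So $\#\Phi^k$ grows at most polynomially.

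Expand $f^k$ as a sum of products of $k$ factors, each of which is either a piece $f_0|_C$ or a point mass $f_1(x)\delta_x$. Since $\Phi$ is invariant under conjugation, each product is supported in at most $\#\Phi^k$ cosets of $N$. Its $N$-norm is therefore at most $\#\Phi^k$ times the product of the operator norms of its factors. Summing, we obtain
\[
\|f^k\|_N\leq\#\Phi^k\,\big(\|f_0\|_K+\|f_1\|_1\big)^k.
\]
Let $k\to\infty$, and then $\|f_1\|_1\to0$. This gives $r_N(f)\leq\|f\|_K$. Applying it to the powers of $f$, we get $r_N(f)\leq r_K(f)$. So $K$ is good, which contradicts the maximality of $N$.

\qed

{\bf Proof of Theorem~\ref{herm}.} By Proposition~\ref{fc} and Hulanicki's observation, (1) implies (2). It is clear that (2) implies (3) and that (3) implies (4).

Suppose that $\Gamma$ has an ICC quotient $\bar\Gamma$. Let $\bar\mu$ be the measure on $\bar\Gamma$ given by Proposition~\ref{icc}. Lifting it and symmetrizing, we get a symmetric probability measure $\mu$ on $\Gamma$ with image $\bar\mu$. The map $\ell^1(\Gamma)\to\ell^1(\bar\Gamma)$ is a unital homomorphism, so the spectrum of $\mu$ contains that of $\bar\mu$. Thus (4) implies (1).

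Finally, a finitely generated group has no ICC quotient if and only if it is virtually nilpotent (\cite{DM}; see also~\cite{FHTV}).

\qed

\section{Further Discussions}

Theorems~\ref{main}, \ref{quasi} and~\ref{herm} show that local and non-local operators have different thresholds. Let $\Gamma$ have intermediate growth; the Grigorchuk group is an example. On any covering of a closed manifold with deck group $\Gamma$, the $L^p$ spectrum of the Laplacian is independent of $p$. Nevertheless, some symmetric random walk on $\Gamma$, necessarily with unbounded jumps, has non-real $\ell^1$ spectrum.

Our proof of Theorem~\ref{main} uses $n\geq3$ both to embed the graph and to prescribe the conductivity by a conformal factor. It does not cover surfaces. Also, the metric we find depends on $p$ and is highly degenerate. We expect that the behavior of the left-invariant metrics on $Sol$ is the exception, and we propose the following.

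\begin{conj}
Let $M_0$ be a closed manifold whose fundamental group has exponential growth. Then for a generic smooth metric on $M_0$, the $L^p$ spectrum of the universal covering contains non-real numbers for every $p\neq2$.
\end{conj}

\end{document}
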